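\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm,amscd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}%
{-3ex plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\eps}{\varepsilon}
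\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\CycSp}{CycSp}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator*{\colim}{colim}

\title{Profinite Galois descent for localized $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction.}

Whenever a profinite group $G$ occurs as a Galois group, the algebraic
$K$-theories of the finite subextensions are related by restrictions
and transfers, and form a Mackey functor on finite $G$-sets. Spectral
Mackey functors of this kind are constructed in \cite{Ba}, the
homological algebra of Mackey functors for infinite groups is
developed in \cite{K}, and Borel completeness for profinite groups is
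studied in \cite{F}. One wants to recover $K$-theory of the base from
$K$-theory of the top of the tower, together with the action of $G$.
This cannot be done integrally. For fields, Thomason \cite{Th} proved
under suitable finiteness assumptions that it can be done after
localization at the Morava $K$-theory $K(1)$.

Ring spectra have a Galois theory of their own \cite{Ro}. Its central
example is the extension of the $K(n)$-local sphere $L_{K(n)}\Sph$ by
the Lubin--Tate spectrum $E_n$, whose Galois group is the Morava
stabilizer group $\G_n$ \cite{DH}. Ausoni and Rognes \cite{AR1},
\cite{AR2} conjectured that algebraic $K$-theory $\K$ satisfies descent
for such extensions after localization at height $n+1$. In particular,
$\K(L_{K(n)}\Sph)$ should be computable from $\K(E_n)$.

The conjecture was originally stated for the telescopic localization
$L_{T(n+1)}$. In this form, Clausen, Mathew, Naumann and Noel proved it
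for finite $p$-groups \cite{CMNN2}, and for finite groups under a
rational condition on the transfer \cite{CMNN1}. For profinite groups
the telescopic form is false: this is the source of the counterexamples
to the telescope conjecture found by Burklund, Hahn, Levy and Schlank
\cite{BHLS}. There remains the form with $L_{K(n+1)}$. Ben-Moshe,
Carmeli, Schlank and Yanovski \cite{BCSY} proved it for the higher
cyclotomic extension, with Galois group $\Z_p^\times$. At an odd prime,
this is the whole Lubin--Tate tower if $n=1$. In general it is a
one-dimensional quotient of a group of dimension $n^2$, and as far as
we know, descent along the whole tower has been open for every
$n \geq 2$.

In this paper we prove it. For every prime $p$ and every $n \geq 1$, we
show that
$$
L_{K(n+1)}\K(L_{K(n)}\Sph) \simeq
\bigl(L_{K(n+1)}\K(E_n)\bigr)^{h\G_n}.
$$
The same holds for every closed subgroup of $\G_n$ and with
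coefficients in an arbitrary algebra, and the descent spectral sequence
has a horizontal vanishing line (Theorem~\ref{galois.thm}).

In fact, nothing is special about $E_n$. Let $N$ be {\em any}
commutative ring spectrum that is not $K(n)$-acyclic. We prove in
Theorem~\ref{below.thm} that for every $K(n+1)$-acyclic associative
ring spectrum $R$, we have
$$
L_{K(n+1)}\K(R) \simeq
\Tot L_{K(n+1)}\K(R \otimes N^{\otimes \bullet+1}).
$$
If $N$ is not $K(n+1)$-acyclic, no condition on $R$ is needed
(Theorem~\ref{same.thm}). We obtain two more results as corollaries.
The first is that the purity theorem of \cite{LMMT}, \cite{CMNN2}
holds with Morava $K$-theories in place of telescopes: for $m \geq 2$,
the spectrum $L_{K(m)}\K(R)$ only depends on the localization of $R$ at
$K(m-1) \oplus K(m)$ (Corollary~\ref{purity.corr}). The second is the
original telescopic conjecture for all finite Galois extensions of the
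$K(n)$-local sphere and for all finite steps of the Lubin--Tate tower,
with no restriction on the order of the group
(Proposition~\ref{finite.prop}).

\medskip

Let us explain where the argument comes from. The difficulty in passing
from finite groups to a profinite one is uniformity: each finite level
satisfies descent with some nilpotence exponent, and the exponents have
to stay bounded. A source of such bounds appears in the last section of
Kaledin's paper \cite{K}. There, derived Mackey profunctors for the
infinite cyclic group are described by ``fixed points data'', that is,
representations glued by maps to Tate constructions. Iterated gluing
vanishes, so that every object is a cone of just two coinduced ones,
although the group has infinitely many finite quotients. The formula of
Nikolaus and Scholze \cite{NS} for topological cyclic homology $\TC$
has the same two-step shape. It follows that if two composable maps of
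cyclotomic spectra vanish once we forget the Frobenius, then their
composition vanishes on $\TC$.

We apply this twice. For a commutative ring spectrum $M$, the unit map
$\Sph \to \THH(M)$ acquires a circle-equivariant retraction after
tensoring with $M$. So $\TC \otimes M$ satisfies descent along
$\Sph \to M$, with exponent $2$. The extra factor $M$ can be removed
$K(n+1)$-locally by the Hopkins--Ravenel theorem, and this is the one
step that fails for telescopes. Thus, to study an extension of height
$n$, we may first tensor everything with Lubin--Tate theory of height
$n+1$. After this, the Lubin--Tate tower of height $n$ becomes an
ordinary tower of finite \'etale covers. A second application of the
same observation gives descent along such a tower, with exponent $4$.

Several of the ingredients have a history. Descent for $\K$ and $\TC$
along $\Sph \to MU$ was proved by Dundas and Rognes \cite{DR}; their
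proof uses connectivity, so it does not pass to chromatic
localizations. The augmentation $\THH(MU) \to MU$ is the basic tool of
\cite{HW} and \cite{HRW}. Nilpotent descent is taken from \cite{M1} and
\cite{MNN}. \'Etale descent for $\TC$ and its hypercompleteness go back
to \cite{GH} and \cite{CM}. The \'etale tower that links heights $n$
and $n+1$ was studied by Torii \cite{To}.

We leave two questions open. We do not treat arbitrary Galois
extensions of an arbitrary $K(n)$-local base. We also do not prove that
$L_{T(n+1)}\K(E_n)$ is $K(n+1)$-local. Whenever it is, our theorem
identifies the target of the original telescopic descent map with the
$K(n+1)$-localization of its source.

\medskip

The text is arranged as follows. Section~\ref{prel.sec} collects the
chromatic facts we need and sets up nilpotent descent for functors.
Section~\ref{trace.sec} recalls trace methods and contains the
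observation on composable maps. In Section~\ref{same.sec}, we prove
descent for $L_{K(m)}\K$ along covers of height $m$ and deduce purity.
Section~\ref{etale.sec} deals with \'etale towers. In
Section~\ref{below.sec}, we combine the two results to get descent
along covers of height $m-1$. Section~\ref{galois.sec} translates this
into Galois descent for profinite, finite and procyclic groups.

\section{Preliminaries.}\label{prel.sec}

We fix a prime $p$ and work with $\infty$-categories as in \cite{L1}.
A {\em ring} is an $\mathbb{E}_1$-ring spectrum, a {\em commutative
ring} is an $\mathbb{E}_\infty$-ring spectrum, and $\otimes$ with no
subscript is the smash product. Functor categories with large source
are formed in a larger universe.

\subsection{Chromatic localizations.}\label{chrom.subs}

For $n \geq 1$, we denote by $K(n)$ the Morava $K$-theory, and by
$T(n)$ the telescope of a $v_n$-self map of a finite spectrum of type
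$n$. We will use the following standard facts (see \cite{Ra} and
\cite[Section 2]{LMMT}).
\begin{itemize}
\item A $T(n)$-equivalence is a $K(n)$-equivalence. Conversely, if $f$
  is a $K(n)$-equivalence, then $f \otimes MU$ is a $T(n)$-equivalence.
\item A ring is $K(n)$-acyclic if and only if it is $T(n)$-acyclic.
\item For any spectrum $X$, the connective cover $\tau_{\geq 0}X \to X$
  and the $p$-completion $X \to X^\wedge_p$ are $T(n)$-equivalences.
\item A $K(n)$-local spectrum is $K(n+1)$-acyclic.
\item If $F$ is a finite spectrum of type $n$, then the endofunctor
  $F \otimes L_{K(n)}(-)$ of the category $\Sp$ of spectra commutes
  with colimits, and it detects equivalences between $K(n)$-local
  spectra.
\end{itemize}

\subsection{Lubin--Tate theory.}

For a perfect field $k$ of characteristic $p$, let $E_n(k)$ be the
Lubin--Tate spectrum of the Honda formal group of height $n$ over $k$.
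This is a $K(n)$-local commutative ring with
$$
\pi_*E_n(k) = W(k)[[u_1,\dots,u_{n-1}]][u^{\pm 1}].
$$
For any complex periodic commutative ring $B$, we denote by
$I_n \subset \pi_0B$ the ideal that cuts out the locus where the formal
group of $B$ has height at least $n$. We need three theorems.

\begin{theorem}\label{lt.thm}
\begin{enumerate}
\item {\normalfont(Hopkins--Ravenel; \cite[Chapter 8]{Ra},
  \cite[Section 10]{M1}.)} A thick tensor ideal in the category of
  $K(n)$-local spectra that contains $E_n(k)$ also contains
  $L_{K(n)}\Sph$.
\item {\normalfont(\cite[Theorem 5.0.2]{L2}.)} Let $B$ be a
  $K(n)$-local complex periodic commutative ring. A homomorphism
  $k \to \pi_0B/I_n$, together with an isomorphism over $\pi_0B/I_n$
  between the Honda formal group and the formal group of $B$,
  determines a map of commutative rings $E_n(k) \to B$.
\item {\normalfont(\cite{BSY}.)} A commutative ring that is not
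  $K(n)$-acyclic admits a map of commutative rings to $E_n(k)$ for some
  algebraically closed $k$.
\end{enumerate}
\end{theorem}

Part (i) is usually stated for $k=\F_{p^n}$. The general case follows
because $E_n(\F_p)$ is a retract of $E_n(k)$, and $E_n(\F_{p^n})$ is a
finite sum of copies of $E_n(\F_p)$. Part (iii) only serves to state
our theorems for arbitrary covers; it is not needed for $MU$ or for
Lubin--Tate spectra.

\subsection{Nilpotent functors.}

Let $a$ be a commutative ring, let $b$ be a commutative $a$-algebra,
and let $\A$ be a full subcategory in the category of associative
$a$-algebras that is closed under $- \otimes_a b$. For a functor $\Phi$
from $\A$ to a stable $\infty$-category $\C$, set
$$
(\Theta_b\Phi)(R) = \Phi(R \otimes_a b), \qquad
\partial_b\Phi = \fib(\Phi \to \Theta_b\Phi).
$$
Both $\Theta_b$ and $\partial_b$ are exact endofunctors of
$\Fun(\A,\C)$, and they commute with postcomposition with exact
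functors. We have a natural map $\eps:\partial_b\Phi \to \Phi$ and its
iterates $\eps^r:\partial_b^r\Phi \to \Phi$. If $a$ is not mentioned,
then $a=\Sph$.

\begin{defn}
A functor $\Phi:\A \to \Sp$ is {\em $b$-nilpotent} if for some $r$, the
map $\eps^r:\partial_b^r\Phi \to \Phi$ is null in $\Fun(\A,\Sp)$. Such
an $r$ is called an {\em exponent} of $\Phi$.
\end{defn}

It is essential that the null-homotopy is natural in $R \in \A$. This
is what will allow us to perform several descents in succession.

\begin{lemma}\label{nil.le}
\begin{enumerate}
\item The $b$-nilpotent functors form a thick subcategory in
  $\Fun(\A,\Sp)$, stable under postcomposition with exact functors
  $\Sp \to \Sp$.
\item If $c$ is a commutative $b$-algebra and $\A$ is closed under
  $- \otimes_a c$, then $\Theta_c\Psi$ is $b$-nilpotent for every
  functor $\Psi$.
\item A $b$-nilpotent functor $\Phi$ lies in the thick subcategory
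  generated by the functors $\Theta_b^s\Phi$, $s \geq 1$.
\item If $\Phi$ is $b$-nilpotent with exponent $r$, then for any
  $R \in \A$, the map
  $$
  \Phi(R) \to \Tot\Phi(R \otimes_a b^{\otimes_a \bullet+1})
  $$
  is an equivalence, and the spectral sequence of the totalization has
  $E_{r+1}^{s,*}=0$ for $s \geq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), only closure under extensions needs an argument. Let
$\Phi' \to \Phi \to \Phi''$ be a fiber sequence, where $\Phi'$ and
$\Phi''$ have exponents $r'$ and $r''$. The map
$\eps^{r''}:\partial_b^{r''}\Phi \to \Phi$ vanishes after projection to
$\Phi''$, so it lifts to a map $g:\partial_b^{r''}\Phi \to \Phi'$. By
naturality, $g \circ \eps^{r'} = \eps^{r'} \circ \partial_b^{r'}(g)=0$.
Thus $r'+r''$ is an exponent of $\Phi$.

For (ii), the product $b \otimes_a c \to c$ gives a retraction of the
map $\Theta_c\Psi \to \Theta_b\Theta_c\Psi$, so that $\eps$ is null.

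For (iii), if $\eps^r$ is null, then $\Phi$ is a retract of its
cofiber. This cofiber is an iterated extension of the functors
$\Theta_b\partial_b^s\Phi$, $0 \leq s < r$, and each of them is a
finite limit of functors $\Theta_b^t\Phi$ with $t \geq 1$.

For (iv), note that $\partial_b^s\Phi(R)$ is the total fiber of the
$s$-cube whose vertex at $S \subset \{1,\dots,s\}$ is
$\Phi(R \otimes_a b^{\otimes_a S})$. By
\cite[Lemma 1.2.4.17]{L1}, it is the fiber of the map from $\Phi(R)$ to
the partial totalization $\Tot_{s-1}$, compatibly with the transition
maps. An $r$-fold transition map in this tower of fibers is obtained by
applying $\partial_b^s$ to $\eps^r$, so it is null. Both claims follow.
\end{proof}

\section{Recollection on trace methods.}\label{trace.sec}

\subsection{Localized $K$-theory.}

We denote by $\K(R)$ the non-connective algebraic $K$-theory of a ring
$R$. This functor commutes with filtered colimits and finite products.
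For $m \geq 2$, we set
$$
\KK_m(R) = L_{K(m)}\K(R).
$$

\begin{theorem}\label{known.thm}
Let $m \geq 2$.
\begin{enumerate}
\item If a map of rings is a $T(m-1)$-equivalence and a
  $T(m)$-equivalence, then it induces a $T(m)$-equivalence on $\K$,
  hence an equivalence on $\KK_m$.
\item For a connective ring $R$, the cyclotomic trace induces an
  equivalence $\KK_m(R) \simeq L_{K(m)}\TC(R)$.
\end{enumerate}
\end{theorem}

Part (i) is the purity theorem of \cite{LMMT} and \cite{CMNN2}. Part
(ii) is a well-known consequence of \cite{DGM} and \cite{Mi}: the fiber
of the trace only depends on $\pi_0R$, so it is a module over $\K(\Z)$,
and $\K(\Z)$ is $K(m)$-acyclic for $m \geq 2$.

\subsection{Cyclotomic spectra.}\label{cyc.subs}

Let $\T$ be the circle group, with its cyclic subgroups $C_q$. We use
the category $\CycSp$ of cyclotomic spectra of \cite{NS}. The forgetful
functor from $\CycSp$ to the category $\Sp^{B\T}$ of spectra with a
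$\T$-action is symmetric monoidal and commutes with colimits.
Topological Hochschild homology $\THH$ is a symmetric monoidal functor
from rings to $\CycSp$, and it commutes with sifted colimits. For a
commutative ring $M$, the ring $\THH(M)$ is the tensor of $M$ with the
space $\T$ in commutative rings \cite[Section IV.2]{NS}. Therefore the
maps $C_q \to \T \to \mathrm{pt}$ induce maps
\begin{equation}\label{aug.eq}
M^{\otimes q} \to \THH(M) \to M.
\end{equation}
The first one is $C_q$-equivariant. The second one is $\T$-equivariant
for the trivial action on $M$.

From now on, $\TC$ stands for $p$-completed topological cyclic
homology. By \cite[Section II.4]{NS}, for a cyclotomic spectrum $X$
that is bounded below, there is a natural fiber sequence
\begin{equation}\label{ns.eq}
\begin{CD}
\TC(X) @>>> \TC^-(X) @>>> \TP(X),
\end{CD}
\end{equation}
where $\TC^-(X)$ and $\TP(X)$ are the $p$-completions of $X^{h\T}$ and
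$(X^{tC_p})^{h\T}$. The second map depends on the Frobenius of $X$, but
its source and target do not. They are exact functors of the underlying
object of $\Sp^{B\T}$, and they invert $p$-adic equivalences.

By \cite[Theorem 2.7]{CMM}, the functor $\TC/p$ commutes with all
colimits of connective cyclotomic spectra. Consequently, if
$X \in \CycSp$ is bounded below and $Y$ is a connective spectrum, the
assembly map is an equivalence
\begin{equation}\label{ass.eq}
(\TC(X) \otimes Y)^\wedge_p \simeq \TC(X \otimes Y).
\end{equation}
On the right-hand side, $\T$ acts trivially on $Y$.

\subsection{A vanishing lemma.}

The following observation is the source of all our uniform bounds.

\begin{lemma}\label{square.le}
Let $X$, $Y$, $Z$ be functors from a category $\A$ to cyclotomic
spectra that are bounded below, and let $f:X \to Y$, $g:Y \to Z$ be
natural transformations. Assume that the $p$-completions of $f$ and $g$
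are null in $\Fun(\A,\Sp^{B\T})$. Then $\TC(g \circ f)$ is null in
$\Fun(\A,\Sp)$.
\end{lemma}

\begin{proof}
The maps $\TC^-(f)$ and $\TP(g)$ are null. By \eqref{ns.eq} and the
first of these vanishings, $\TC(f)$ factors through
$\Omega\TP(Y) \to \TC(Y)$. The composition of the latter map with
$\TC(g)$ factors through $\Omega\TP(g)$, hence is null.
\end{proof}

\section{Covers of the same height.}\label{same.sec}

\subsection{Descent.}

We begin with a statement that involves no chromatic localization.

\begin{prop}\label{tc.prop}
Let $M$ be a connective commutative ring. Then the functor
$$
R \mapsto (\TC(R) \otimes M)^\wedge_p
$$
on connective rings is $M$-nilpotent with exponent $2$.
\end{prop}

\begin{proof}
Let $I \in \CycSp$ be the fiber of the unit map $\Sph \to \THH(M)$. It
is bounded below. Since $\THH$ is symmetric monoidal, we have
$(\partial_M^s\THH)(R) = \THH(R) \otimes I^{\otimes s}$. By
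\eqref{ass.eq}, the map $\eps^2$ for our functor is then obtained by
applying $\TC$ to the composition
\begin{equation}\label{two.eq}
\THH(R) \otimes I^{\otimes 2} \otimes M \to
\THH(R) \otimes I \otimes M \to \THH(R) \otimes M.
\end{equation}
The map $M \to \THH(M) \otimes M$ has a $\T$-equivariant retraction
$$
\THH(M) \otimes M \to M \otimes M \to M
$$
given by \eqref{aug.eq} and the product in $M$. Therefore the map
$I \otimes M \to M$ from its fiber is null in $\Sp^{B\T}$. Each of the
two maps in \eqref{two.eq} is the tensor product of this fixed map with
a functor of $R$. Thus both are null in $\Sp^{B\T}$, naturally in $R$,
and Lemma~\ref{square.le} applies.
\end{proof}

\begin{theorem}\label{same.thm}
Let $m \geq 2$, and let $M$ be a commutative ring that is not
$K(m)$-acyclic. Then the functor $\KK_m$ on the category of all rings
is $M$-nilpotent. In particular, for any ring $R$ we have
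$$
\KK_m(R) \simeq \Tot\KK_m(R \otimes M^{\otimes \bullet+1}).
$$
\end{theorem}

\begin{proof}
Let $M_0 = \tau_{\geq 0}M$. Consider the class of those $K(m)$-local
spectra $Y$ for which the functor
$$
R \mapsto L_{K(m)}(\TC(R) \otimes Y)
$$
on connective rings is $M_0$-nilpotent. By Lemma~\ref{nil.le}~(i), this
class is a thick tensor ideal. By Proposition~\ref{tc.prop}, it
contains $L_{K(m)}M_0 \simeq L_{K(m)}M$. By Theorem~\ref{lt.thm}~(iii),
some $E_m(k)$ is a module over $M$. It is then a retract of
$L_{K(m)}(M \otimes E_m(k))$, so it lies in our class. By
Theorem~\ref{lt.thm}~(i), so does $L_{K(m)}\Sph$. In view of
Theorem~\ref{known.thm}~(ii), this means that $\KK_m$ is
$M_0$-nilpotent on connective rings.

Now apply Lemma~\ref{nil.le}~(iii) and precompose with $\tau_{\geq 0}$.
We see that on the category of all rings, the functor
$R \mapsto \KK_m(\tau_{\geq 0}R)$ lies in the thick subcategory
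generated by the functors
$$
R \mapsto \KK_m(\tau_{\geq 0}R \otimes M_0^{\otimes s}),
\qquad s \geq 1.
$$
For any $s \geq 0$, the map
$\tau_{\geq 0}R \otimes M_0^{\otimes s} \to R \otimes M^{\otimes s}$ is
a $T(i)$-equivalence for all $i \geq 1$. Since $m-1 \geq 1$, it induces
an equivalence on $\KK_m$ by Theorem~\ref{known.thm}~(i). Thus $\KK_m$
lies in the thick subcategory generated by $\Theta_M^s\KK_m$,
$s \geq 1$, and we conclude by Lemma~\ref{nil.le}~(i), (ii) and (iv).
\end{proof}

\subsection{Purity.}

We can now remove the telescopes from Theorem~\ref{known.thm}~(i).

\begin{corr}\label{purity.corr}
Let $m \geq 2$, and let $R \to R'$ be a map of rings that is a
$K(m-1)$-equivalence and a $K(m)$-equivalence. Then
$\KK_m(R) \to \KK_m(R')$ is an equivalence.
\end{corr}

\begin{proof}
For every $s \geq 1$, the map
$R \otimes MU^{\otimes s} \to R' \otimes MU^{\otimes s}$ is a
$T(m-1)$-equivalence and a $T(m)$-equivalence. By
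Theorem~\ref{known.thm}~(i), it induces an equivalence on $\KK_m$. Now
apply Theorem~\ref{same.thm} with $M=MU$.
\end{proof}

\begin{exa}
The map $L_n^f\Sph \to L_n\Sph$ from the finite localization of the
sphere to its $E_n$-localization is a $K(i)$-equivalence for every $i$.
Thus it induces an equivalence on $\KK_m$ for every $m \geq 2$,
although it is not an equivalence for $n \geq 2$ \cite{BHLS}. Likewise,
$\KK_{n+1}(L_{T(n)}\Sph) \simeq \KK_{n+1}(L_{K(n)}\Sph)$ for every
$n \geq 1$.
\end{exa}

\section{\'Etale towers.}\label{etale.sec}

\subsection{The setup.}

In this section, $a$ is a connective commutative ring such that
$\pi_0a$ is a local ring with residue characteristic $p$. We are given
a sequence
$$
b_0 \to b_1 \to b_2 \to \cdots
$$
of non-zero finite \'etale commutative $a$-algebras, and $b$ is its
colimit.

\begin{prop}\label{etale.prop}
The functor $\TC$ on connective $a$-algebras is $b$-nilpotent with
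exponent $4$.
\end{prop}

The proof occupies the rest of the section. Set
$$
\Lambda = \THH(a), \qquad \Lambda_j = \THH(b_j), \qquad
J_j = \fib(\Lambda \to \Lambda_j).
$$
Then $J = \colim_j J_j$ is the fiber of the map $\Lambda \to \THH(b)$.
We have $\pi_0\Lambda = \pi_0a$, and if we forget the circle action,
$\Lambda_j \simeq \Lambda \otimes_a b_j$ by \'etale base change
\cite{M2}. Thus $\Lambda_j$ is a finitely generated projective
$\Lambda$-module, and $\pi_0\Lambda_j = \pi_0b_j$.

\subsection{Splittings at finite level.}

The map $\Lambda \to \Lambda_j$ need not split $\T$-equivariantly, but
it does split over every finite $p$-subgroup.

\begin{lemma}\label{split.le}
For any $j$ and any power $q$ of $p$, the map $\Lambda \to \Lambda_j$
has a $C_q$-equivariant $\Lambda$-linear retraction.
\end{lemma}

\begin{proof}
In the category of $\Lambda$-modules in $\Sp^{B\T}$, dualizability can
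be checked after forgetting the action. Thus $\Lambda_j$ is a
dualizable commutative algebra in this category, and it has an
equivariant trace map $\tr:\Lambda_j \to \Lambda$. On $\pi_0$, this is
the usual trace of the finite \'etale algebra $\pi_0b_j$ over $\pi_0a$.

The trace of a non-zero finite \'etale algebra over a field is
surjective, so we can choose $y \in \pi_0b_j$ such that $\tr(y)$ is a
unit. Since $\tr(y^q) \equiv \tr(y)^q \bmod p$, the element $\tr(y^q)$
is a unit as well. By \eqref{aug.eq}, we have a $C_q$-equivariant map
$$
\begin{CD}
x:\Sph \simeq \Sph^{\otimes q} @>{y^{\otimes q}}>> b_j^{\otimes q}
@>>> \Lambda_j,
\end{CD}
$$
and its underlying class in $\pi_0\Lambda_j$ is $y^q$. Consider the
$C_q$-equivariant $\Lambda$-linear composition
$$
\begin{CD}
\Lambda @>>> \Lambda_j @>{x}>> \Lambda_j @>{\tr}>> \Lambda.
\end{CD}
$$
After forgetting the action, it is multiplication by the unit
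$\tr(y^q)$. Therefore it is an equivalence.
\end{proof}

\subsection{Passage to the limit.}

We now let the subgroup and the cover grow simultaneously. The argument
is a variant of \cite[Lemma 11.22]{BS}.

\begin{lemma}\label{limit.le}
In the category of $\Lambda$-modules in $\Sp^{B\T}$, there is a
$p$-adic equivalence $J' \to J$ such that the composition
$$
J' \otimes_\Lambda J' \to J \otimes_\Lambda J \to \Lambda
$$
is null.
\end{lemma}

\begin{proof}
Set $J_j' = J_j \otimes (\T/C_{p^j})_+$ and $J' = \colim_j J'_j$. Each
projection $\T/C_{p^j} \to \T/C_{p^{j+1}}$ is a map of circles of
degree $p$. Therefore the map
$\colim_j\Sigma^\infty_+(\T/C_{p^j}) \to \Sph$ is a $p$-adic
equivalence, and so is the induced map $J' \to J$. Let
$f:J' \to \Lambda$ be its composition with $J \to \Lambda$.

By Lemma~\ref{split.le}, the map $J_j \to \Lambda$ is null
$C_{p^j}$-equivariantly. By the adjunction between induction and
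restriction, this says that $f$ vanishes on $J'_j$. Represent $J'$ as a
mapping telescope, that is, as a colimit over a half-line with vertices
$j \geq 0$. We get a cofiber sequence
$$
\bigoplus_j J'_j \to J' \to \Sigma\bigoplus_j J'_j,
$$
and $f$ factors through the second map. Hence $f \otimes f$ factors
through
\begin{equation}\label{top.eq}
J' \otimes_\Lambda J' \to
\Sigma^2\bigoplus_{i,j}J'_i \otimes_\Lambda J'_j.
\end{equation}
The source of \eqref{top.eq} is a colimit over a quadrant with its
square grid, and \eqref{top.eq} is the quotient by the part that lies
over the $1$-skeleton. But the $1$-skeleton contains the staircase
$(0,0) \to (1,0) \to (1,1) \to \cdots$, which is cofinal. So the
telescope along the staircase already maps to $J' \otimes_\Lambda J'$
by an equivalence. Thus \eqref{top.eq} is null.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{etale.prop}]
For a connective $a$-algebra $R$, we have
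$\THH(R \otimes_a b) \simeq \THH(R) \otimes_\Lambda \THH(b)$ in
$\CycSp$. Therefore
$$
(\partial_b^s\THH)(R) = \THH(R) \otimes_\Lambda J^{\otimes_\Lambda s},
$$
and these cyclotomic spectra are bounded below. Each of the two maps
$$
\partial_b^4\THH \to \partial_b^2\THH \to \THH
$$
is the tensor product over $\Lambda$ of a functor of $R$ with the fixed
map $J \otimes_\Lambda J \to \Lambda$. By Lemma~\ref{limit.le}, their
$p$-completions are null in $\Sp^{B\T}$, naturally in $R$. It remains
to apply Lemma~\ref{square.le}.
\end{proof}

\section{Covers one height below.}\label{below.sec}

For the rest of the paper, we fix $n \geq 1$ and write
$\KK = \KK_{n+1}$. We denote by $\A_n$ the category of
$K(n+1)$-acyclic rings. It contains all $K(n)$-local rings, and it is
closed under tensor product with any ring. By
Corollary~\ref{purity.corr},
\begin{equation}\label{inv.eq}
\text{the functor } \KK:\A_n \to \Sp
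\text{ inverts $K(n)$-equivalences.}
\end{equation}

\subsection{An auxiliary tower.}

Let $k$ be a perfect field of characteristic $p$, and set
$$
M = E_{n+1}(k), \qquad A = L_{K(n)}M, \qquad a = \tau_{\geq 0}A.
$$
It is well known (see \cite{Ho}, \cite{To}) that
$$
\pi_0A = \bigl(W(k)[[u_1,\dots,u_n]][u_n^{-1}]\bigr)^\wedge_{I_n},
\qquad I_n = (p,u_1,\dots,u_{n-1}).
$$
This is a complete local ring with maximal ideal $I_n$ and residue
field $\kappa = k((u_n))$. Over $\kappa$, the formal group of $A$ has
height exactly $n$.

\begin{lemma}\label{tower.le}
There is a sequence $b_0 \to b_1 \to \cdots$ of non-zero finite \'etale
commutative $a$-algebras, with colimit $b$, and a map of commutative
rings $E_n(k) \to L_{K(n)}b$.
\end{lemma}

\begin{proof}
By Lazard's theorem (see \cite[Section 5]{G}), the scheme of
isomorphisms between two formal groups of height exactly $n$ over
$\kappa$ is the spectrum of the colimit $\overline{b}$ of a sequence of
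non-zero finite \'etale $\kappa$-algebras. Apply this to the formal
group of $A$ and the Honda formal group. Since $\pi_0a = \pi_0A$ is a
complete local ring, the sequence lifts to a sequence of finite \'etale
$\pi_0a$-algebras. By \cite[Theorem 7.5.0.6]{L1}, it lifts further to a
sequence of finite \'etale $a$-algebras $b_j$.

The ring $B = L_{K(n)}b$ is an algebra over $L_{K(n)}a = A$, so it is
complex periodic. The quotient $\pi_0B/I_n$ is an algebra over
$\overline{b}$. Hence it receives a homomorphism from
$k \subset \kappa$, and over it, the formal group of $B$ is identified
with the Honda formal group. Theorem~\ref{lt.thm}~(ii) gives the
required map.
\end{proof}

\subsection{The descent theorem.}

We can now prove our main result.

\begin{theorem}\label{below.thm}
Let $N$ be a commutative ring that is not $K(n)$-acyclic. Then the
functor $\KK:\A_n \to \Sp$ is $N$-nilpotent. In particular, for any
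$K(n+1)$-acyclic ring $R$ we have
$$
L_{K(n+1)}\K(R) \simeq
\Tot L_{K(n+1)}\K(R \otimes N^{\otimes \bullet+1}).
$$
\end{theorem}

\begin{proof}
Choose a map $N \to E_n(k)$ by Theorem~\ref{lt.thm}~(iii), and let $M$,
$A$, $a$, $b$ be as in the previous subsection. By
Lemma~\ref{tower.le}, $L_{K(n)}b$ is a commutative $N$-algebra.

By Theorem~\ref{same.thm} and Lemma~\ref{nil.le}~(iii), the functor
$\KK$ lies in the thick subcategory generated by the functors
$\Theta_M^s\KK$, $s \geq 1$. So it suffices to prove that the
restriction of each of them to $\A_n$ is $N$-nilpotent. Fix $s \geq 1$.
Make $P = L_{K(n)}(M^{\otimes s})$ into a commutative $A$-algebra via
the first factor, and set
$$
\rho(R) = \tau_{\geq 0}L_{K(n)}(R \otimes P), \qquad
D_t = L_{K(n)}(P \otimes_a b^{\otimes_a t}), \quad t \geq 0.
$$
Then $\rho$ is a functor from $\A_n$ to connective $a$-algebras, and
$D_t$ is a commutative ring. We have natural $K(n)$-equivalences
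$$
\begin{CD}
\rho(R) \otimes_a b^{\otimes_a t} @>>> L_{K(n)}(R \otimes D_t)
@<<< R \otimes D_t.
\end{CD}
$$
All three rings are $K(n+1)$-acyclic, being algebras over $a$, and the
first one is connective. By \eqref{inv.eq} and
Theorem~\ref{known.thm}~(ii), we obtain an equivalence
\begin{equation}\label{dt.eq}
L_{K(n+1)}\TC(\rho(R) \otimes_a b^{\otimes_a t}) \simeq
\KK(R \otimes D_t)
\end{equation}
natural in $R \in \A_n$. By Proposition~\ref{etale.prop} and
Lemma~\ref{nil.le}~(iii), the functor \eqref{dt.eq} for $t=0$ lies in
the thick subcategory generated by the functors \eqref{dt.eq} for
$t \geq 1$. If $t=0$, this functor is $\Theta_M^s\KK$, again by
\eqref{inv.eq}. If $t \geq 1$, then $D_t$ is a commutative algebra over
$L_{K(n)}b$, hence over $N$, and the functor is $N$-nilpotent by
Lemma~\ref{nil.le}~(ii). Lemma~\ref{nil.le}~(i) and (iv) complete the
proof.
\end{proof}

\begin{remark}
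The assumption on $N$ cannot be weakened. If $N$ is $K(n)$-acyclic,
then all the terms of the totalization vanish by \eqref{inv.eq}, while
$\KK(E_n(k)) \neq 0$ by redshift \cite{BSY}.
\end{remark}

\section{Galois descent.}\label{galois.sec}

\subsection{Profinite groups.}

Let $E = E_n(\F_{p^n})$, and let $\G = \G_n$ be the extended Morava
stabilizer group. For a closed subgroup $H \subset \G$, Devinatz and
Hopkins construct a $K(n)$-local commutative ring $E^{hH}$, with
$E^{h\G} = L_{K(n)}\Sph$ and $E^{h\{1\}} = E$. We need the following
properties of these rings (\cite{DH}, \cite[Section 5.4]{Ro}).
\begin{enumerate}
\item If $U \subset H$ is open and normal, then $E^{hH} \to E^{hU}$ is
  a faithful $K(n)$-local Galois extension with group $H/U$.
\item The map $\colim_U E^{hU} \to E$, with the colimit over all such
  $U$, is a $K(n)$-equivalence.
\item There is an equivalence of commutative rings
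  $L_{K(n)}(E^{hH} \otimes E) \simeq C(\G/H,E)$, natural in $H$. Here
  for a profinite set $S = \lim S_i$, we write
  $C(S,E) = L_{K(n)}\colim_i \prod_{S_i}E$.
\end{enumerate}

Fix a closed subgroup $H$, and let $Q = E^{hH}$. For an associative
$Q$-algebra $R$, set
$$
R_U = R \otimes_Q E^{hU}, \qquad R_\infty = R \otimes_Q E.
$$
By \eqref{inv.eq}, it makes no difference for $\KK$ whether these
tensor products are $K(n)$-localized. By (ii) and \eqref{inv.eq}, we
have
$$
\KK(R_\infty) \simeq L_{K(n+1)}\colim_U \K(R_U),
$$
and the action of $H$ on $\K(R_U)$ factors through $H/U$. Thus
$\KK(R_\infty)$ is a discrete $H$-object in $K(n+1)$-local spectra. Its
{\em continuous homotopy fixed points} are defined in the usual way:
\begin{equation}\label{hfp.eq}
\KK(R_\infty)^{hH} =
\Tot L_{K(n+1)}\colim_U C^\bullet(H/U,\K(R_U)).
\end{equation}
Here for a finite group $G$ acting on a spectrum or a ring $Y$, we
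denote by $C^\bullet(G,Y)$ the standard cosimplicial object with terms
$C^s(G,Y) = \prod_{G^s}Y$.

\begin{theorem}\label{galois.thm}
For any closed subgroup $H \subset \G$ and any $E^{hH}$-algebra $R$,
the natural map
$$
\KK(R) \to \KK(R_\infty)^{hH}
$$
is an equivalence. For any finite spectrum $F$ of type $n+1$, there is
a strongly convergent spectral sequence
$$
E_2^{s,t} = H^s\bigl(H,\pi_t(F \otimes \KK(R_\infty))\bigr)
\Rightarrow \pi_{t-s}(F \otimes \KK(R)),
$$
where $H^s(H,-)$ is continuous cohomology with coefficients in a
discrete module. We have $E_{r+1}^{s,t}=0$ for $s \geq r$, for some $r$
that does not depend on $R$ or $F$. In particular,
$$
L_{K(n+1)}\K(E^{hH}) \simeq \bigl(L_{K(n+1)}\K(E)\bigr)^{hH}.
$$
\end{theorem}

\begin{proof}
We first check that $L_{K(n)}(Q \otimes E)$ receives a map of
commutative $Q$-algebras from $E$, where $Q$ acts on the first factor.
By (iii), the map $L_{K(n)}(Q \otimes E) \to L_{K(n)}(E \otimes E)$ is
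the pullback $C(\G/H,E) \to C(\G,E)$. The projection $\G \to \G/H$ has
a continuous section, so this pullback has a retraction in commutative
rings. Composing the inclusion $E \to L_{K(n)}(E \otimes E)$ of the
first factor with this retraction, we get the required map.

Now take $a=Q$ and $b=E$ in Lemma~\ref{nil.le}. We claim that the
functor $\KK$ on $Q$-algebras is $E$-nilpotent in this relative sense.
By Theorem~\ref{below.thm} for $N=E$, it lies in the thick subcategory
generated by the functors
$$
R \mapsto \KK(R \otimes E^{\otimes s}) \simeq
\KK\bigl(R \otimes_Q L_{K(n)}(Q \otimes E^{\otimes s})\bigr),
\qquad s \geq 1,
$$
where the equivalence is given by \eqref{inv.eq}. By the previous
paragraph, $L_{K(n)}(Q \otimes E^{\otimes s})$ receives a map of
commutative $Q$-algebras from $E$. So the claim follows from
Lemma~\ref{nil.le}~(i) and (ii). By Lemma~\ref{nil.le}~(iv), we get
\begin{equation}\label{amitsur.eq}
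\KK(R) \simeq \Tot\KK(R \otimes_Q E^{\otimes_Q \bullet+1}).
\end{equation}
The same holds after tensoring with $F$, with the same exponent, and
this gives the vanishing line.

It remains to identify the cosimplicial spectrum in
\eqref{amitsur.eq}. By (ii) and (i) respectively, the two maps of
cosimplicial rings
$$
R \otimes_Q E^{\otimes_Q \bullet+1} \longleftarrow
\colim_U R \otimes_Q (E^{hU})^{\otimes_Q \bullet+1} \longrightarrow
\colim_U C^\bullet(H/U,R_U)
$$
are termwise $K(n)$-equivalences. By \eqref{inv.eq}, they induce
equivalences on $\KK$. Since $\K$ commutes with filtered colimits and
finite products, the right-hand side of \eqref{amitsur.eq} coincides
with \eqref{hfp.eq}. Finally, $F \otimes L_{K(n+1)}(-)$ commutes with
colimits. So after tensoring with $F$, the homotopy groups of the
cosimplicial spectrum in \eqref{hfp.eq} form the complex of continuous
cochains of $H$ with coefficients in the discrete module
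$$
\colim_U \pi_*(F \otimes \KK(R_U)) = \pi_*(F \otimes \KK(R_\infty)).
$$
This gives the $E_2$-term.
\end{proof}

\subsection{Finite groups.}

For a finite group, the descent statement can be lifted back to the
telescopic localization. The device that does this is the Mackey
functor structure on $K$-theory, used as in \cite{CMNN2}.

\begin{prop}\label{finite.prop}
Let $G$ be a finite group, and let $A \to B$ be a faithful $K(n)$-local
$G$-Galois extension of commutative rings. Assume that for some
commutative ring $N$ that is not $K(n)$-acyclic, the Galois extension
$L_{K(n)}(A \otimes N) \to L_{K(n)}(B \otimes N)$ is trivial. Then
$$
L_{T(n+1)}\K(A) \simeq \bigl(L_{T(n+1)}\K(B)\bigr)^{hG}.
$$
\end{prop}

\begin{proof}
The functors $\Phi:\A_n \to \Sp$ for which $\Phi(A) \to \Phi(B)^{hG}$
is an equivalence form a thick subcategory. It contains
$\Theta_N^s\KK$ for every $s \geq 1$. Indeed, by the assumption and
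\eqref{inv.eq}, the $G$-object $\KK(B \otimes N^{\otimes s})$ is
coinduced from $\KK(A \otimes N^{\otimes s})$. By
Theorem~\ref{below.thm} and Lemma~\ref{nil.le}~(iii), we conclude that
$\KK(A) \simeq \KK(B)^{hG}$.

Let $\C$ be the category of dualizable $K(n)$-local $B$-modules. The
group $G$ acts on $\C$, and by Galois descent for modules, $\C^{hG}$ is
the category of dualizable $K(n)$-local $A$-modules. By \cite{BGS} and
\cite[Section 2]{CMNN2}, there is a genuine $G$-equivariant ring
spectrum $X$ whose fixed points under a subgroup $G' \subset G$ are the
connective $K$-theory of $\C^{hG'}$. Passing from perfect to dualizable
modules does not change $T(n+1)$-localized $K$-theory
\cite[Section 4]{CMNN2}. (The Verdier quotient is annihilated by a
finite spectrum of type $n$, so its $K$-theory is $T(n+1)$-acyclic by
Theorem~\ref{known.thm}~(i).) Thus if $L$ is either $L_{K(n+1)}$ or
$L_{T(n+1)}$, the descent map for $L\K$ is the second map in
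$$
L(X_{hG}) \to L(X^G) \to (LX)^{hG},
$$
where on the right, $X$ stands for the underlying spectrum. The
composition is the norm map, and it is an equivalence for both choices
of $L$ by Tate vanishing \cite{Ku}. Therefore $L\K$ satisfies descent
if and only if $L$ annihilates the cofiber
$(X \otimes \widetilde{E}G)^G$ of the map $X_{hG} \to X^G$.

This cofiber is a ring. We have shown that it is $K(n+1)$-acyclic, so
it is also $T(n+1)$-acyclic.
\end{proof}

\begin{exa}
Every faithful finite Galois extension $L_{K(n)}\Sph \to B$ satisfies
the assumption, with $N=B$. So does the extension $E^{hH} \to E^{hU}$
for any closed $H \subset \G$ and open normal $U \subset H$. Here one
takes $N=E$, and uses (iii) and a continuous section of the projection
$\G/U \to \G/H$. The assumption is also preserved by base change along
any map of $K(n)$-local commutative rings.
\end{exa}

\subsection{The procyclic case.}

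To conclude, we spell out Theorem~\ref{galois.thm} for the smallest
infinite subgroups of $\G$.

\begin{corr}
Let $H \subset \G$ be a closed subgroup isomorphic to $\Z_p$, with a
topological generator $g$. Then there is a fiber sequence
$$
\begin{CD}
\KK(E^{hH}) @>>> \KK(E) @>{g-1}>> \KK(E).
\end{CD}
$$
\end{corr}

\begin{proof}
Restricting cochains to the dense subgroup $\Z \subset H$ generated by
$g$ gives a map $\KK(E)^{hH} \to \KK(E)^{h\Z}$. Tensor it with a finite
spectrum $F$ of type $n+1$. On the $E_2$-terms of the two spectral
sequences, we get the restriction maps $H^s(\Z_p,V) \to H^s(\Z,V)$ for
the discrete $p$-primary torsion modules
$V = \pi_t(F \otimes \KK(E))$. These maps are isomorphisms, and both
sides vanish for $s \geq 2$. Thus our map is an equivalence, and
$\KK(E)^{h\Z}$ is the fiber of $g-1$.
\end{proof}

For $n=1$ and an Adams operation $g$, this recovers the
$K(2)$-local descent statement that enters the disproof of the
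telescope conjecture in \cite{BHLS}, where it is deduced from
\cite{BCSY}. By \cite{BHLS}, the corresponding sequence for
$L_{T(2)}\K$ fails to be a fiber sequence when $g$ is sufficiently
close to the identity. So in Theorem~\ref{galois.thm}, in contrast with
Proposition~\ref{finite.prop}, Morava $K$-theory cannot be replaced by
the telescope.

\end{document}
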